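# Voevodsky's motives are modules over motivic cohomology, integrally

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every noetherian scheme $S$ of finite dimension, we prove that Voevodsky's category $DM(S)$ with integral coefficients is the category of modules over his motivic Eilenberg–Mac Lane spectrum. For fields of characteristic $p$ this removes the inversion of $p$ from the Röndigs–Østvær theorem. Over a perfect field, the same argument identifies motives with matrix transfers, and motives with finite flat transfers, with $\mathrm{kgl}$-modules. We then show that Voevodsky's spectrum agrees with Spitzweck's after pullback to any perfect field. As a result, Voevodsky's base change conjecture and the localization property of $DM$ hold integrally for a large class of schemes. This class contains all smooth schemes over rings of integers and all regular schemes over fields.

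## 1. Introduction

All base schemes are noetherian of finite Krull dimension. Let $DM(S)$ be the stable category of motives with integral coefficients, built from Nisnevich sheaves with Suslin–Voevodsky transfers [CD1, §11.1]. Forgetting transfers sends its unit to a commutative algebra $H^V_S\in SH(S)$, Voevodsky's Eilenberg–Mac Lane spectrum.

Let $H_S$ be Spitzweck's motivic cohomology spectrum [Spi]. It is pulled back from $\operatorname{Spec}\mathbb Z$ and equals the zeroth slice of the sphere [BEM]. Its modules have a six-functor formalism. There is a natural map of commutative algebras $\mu_S:H_S\to H^V_S$.

We study two questions.

1. Is a category of motives defined by transfers the category of modules over the cohomology theory that it represents?
2. Is $\mu_S$ an equivalence? A positive answer for all $S$ would give Voevodsky's conjecture that $H^V$ is stable under base change [Voe1, Conjecture 17].

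### Previous results

For $DM$, the first question was answered in these cases:

- over fields of characteristic zero, by Röndigs–Østvær [RØ];
- over perfect fields of characteristic $p$, after inverting $p$, by Hoyois–Kelly–Østvær [HKØ, Theorem 5.8];
- over regular schemes of equal characteristic, after inverting the exponential characteristic, by Cisinski–Déglise [CD2, Theorem 3.1].

The strongest result known to us is due to Zhang [Zha]. It answers both questions for every $S$, after inverting all positive residue characteristics of $S$. Over $\operatorname{Spec}\mathbb Z$ this means rational coefficients. With integral coefficients, localization for $DM$ was known for closed immersions between schemes smooth over a common base [CD1].

The first question has also been answered over perfect fields for other transfers, again after inverting the exponential characteristic. See Elmanto–Kolderup [EKo] for a general framework, Bachmann [Bac, Corollary 4.3] for finite flat transfers, and Garkusha [Gar, Theorem 9.8] for matrix transfers. Integral answers were known for framed and finite syntomic transfers, whose moduli are smooth [Hoy2], [EHKSY3].

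### New results

**Theorem A.** *For every $S$, the canonical symmetric monoidal functor*
$$\operatorname{Mod}_{H^V_S}(SH(S))\longrightarrow DM(S)$$
*is an equivalence. The analogous statement holds for every category of correspondences with finite supports (Definition 4.1). This includes finite flat correspondences and $K$-correspondences.*

In particular, $DM(k)\simeq\operatorname{Mod}_{H\mathbb Z}(SH(k))$ for every field $k$. The theorems of Bachmann and Garkusha also hold without inverting the characteristic (Corollary 4.3).

Call a point $s\in S$ **good** if there is a regular local homomorphism $A\to\mathcal O^h_{S,s}$, where $A$ is a noetherian local ring with perfect residue field. Here *regular* means flat with geometrically regular fibres. Call $S$ good if all its points are good.

Every point with perfect residue field is good. The following schemes are therefore good, or are good directly from the definition:

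- all $\mathbb Q$-schemes, and spectra of orders in number fields;
- regular schemes over a field (take $A$ to be the prime field);
- unramified regular schemes (take $A=\mathbb Z_{(p)}$ at points of mixed characteristic);
- varieties with isolated singularities over a perfect field;
- all schemes smooth over a good scheme.

**Theorem B.** *Let $S$ be any base scheme.*

1. *For every morphism $x:\operatorname{Spec}k\to S$ with $k$ a perfect field, $x^*\mu_S:H_k\to x^*H^V_S$ is an equivalence.*
2. *Let $\Lambda\subset\mathbb Q$ be a subring. Suppose that each point of $S$ is good or has residue characteristic invertible in $\Lambda$. Then $\mu_S\otimes\Lambda$ is an equivalence.*

Theorems A and B recover Zhang's comparison by extension of scalars. With integral coefficients they give the following.

**Corollary C.**

1. *If $S$ is good, then $DM(S)\simeq\operatorname{Mod}_{H_S}(SH(S))$.*
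2. *For every morphism $g:S'\to S$ of good schemes, $g^*H^V_S\simeq H^V_{S'}$.*
3. *The categories $DM$ satisfy localization for every closed immersion of good schemes, for example $\operatorname{Spec}\mathbb F_p\to\operatorname{Spec}\mathbb Z$.*
4. *If $X$ is smooth over a ring of integers $\mathcal O$, then $\operatorname{Hom}_{DM(\mathcal O)}(M(X),\mathbb Z(n)[m])$ is the Bloch–Levine motivic cohomology group $\mathbb H^{m-2n}_{\mathrm{Zar}}(X,z^n(-,\bullet))$.*

We do not prove Voevodsky's conjecture for all schemes. The remaining case concerns points that are not good. These are singular or ramified points with imperfect residue field.

### Method

The Röndigs–Østvær argument uses dualizability of smooth varieties, and hence resolution of singularities or alterations. We use instead that every correspondence is supported on a finite scheme. This lets us resolve the whole functor $X\mapsto\mathbb Z_{\mathrm{tr}}(X)$ by push-forwards along finite morphisms. Theorem A then reduces to the projection formula for finite morphisms in $SH$.

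The same resolution shows that $x^*H^V_S$ is effective. We compute its weight zero part by proving a cancellation theorem for correspondences out of henselian schemes.

Several ideas come from earlier work. Identifying a spectrum through effectivity and cancellation goes back to Suslin [Sus]; see also [Bac]. The divisors in §6 are essentially Voevodsky's [Voe2]. Henselized simplices appear in [DKØ]. The link between finite supports and the six operations appears in [EHKSY2].

## 2. Conventions and quoted results

We work with $\infty$-categories. The category $Sm_S$ consists of separated smooth $S$-schemes of finite type. Unmarked products are over $S$. Presheaves take values in spectra, and abelian groups are regarded as Eilenberg–Mac Lane spectra.

Put $G=(\mathbb G_m,1)$. For a presheaf $P$ and $X\in Sm_S$,
$$(X_+\wedge P)(U)=\bigoplus_{X(U)}P(U),$$
and $\Omega_GP(U)$ is the summand of $P(U\times\mathbb G_m)$ that vanishes at $1$. The motivic localization $L_{\mathrm{mot}}$ is the colimit of the iterates of Nisnevich sheafification and of $L_{\mathbb A^1}P=|P(-\times\Delta^\bullet)|$.

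A *prespectrum* is a sequence of presheaves with maps $P_n\to\Omega_GP_{n+1}$. It is *local* if these maps are equivalences and each $P_n$ is motivically local. Local prespectra form $SH(S)$. The localization functor is
$$(QP)_n=\operatorname*{colim}_m\Omega_G^mL_{\mathrm{mot}}P_{n+m}.\tag{1}$$
Maps inverted by $Q$ are *stable equivalences*. By (1), a functor that commutes with colimits, $\Omega_G$ and $L_{\mathrm{mot}}$ commutes with $Q$. We use the same notions on slice sites $Sm_S/U_0$.

We quote the following results.

**(F1) Six operations** [Ayo], [CD1, Theorem 2.4.50]. The categories $SH$ satisfy localization and smooth base change. For $u$ smooth with tangent bundle $\mathcal T_u$, we have $u_\sharp\simeq u_!\Sigma^{\mathcal T_u}$. For $f$ finite, $f_*=f_!$ preserves colimits, commutes with base change, and satisfies the projection formula.

**(F2) Detection.** Pullbacks to the residue fields of $S$ are jointly conservative on $SH(S)$ [BH, Proposition B.3]. Over a field, an object that is $i$-connective for all $i$ in the homotopy $t$-structure is zero (Morel; see [Hoy1, §2]). In characteristic $p$, pullback to the perfect closure of a field is an equivalence on $SH[1/p]$ [EKh].

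**(F3) Relative cycles** [SV]. Let $U$ be noetherian and $Y\to U$ separated of finite type. Let $c(Y/U)$ be the group of universally integral relative zero-cycles with support finite over $U$. Thus $\mathrm{Cor}_S(U,X)=c(X_U/U)$.

- These groups have pullbacks along all maps $U'\to U$, and compatible push-forwards along $U$-morphisms.
- A cycle is determined over the generic points of $U$. The support of a pullback lies in the preimage of the support.
- If $Y$ is finite over $U$, then $U'\mapsto c(Y_{U'}/U')$ is a cdh sheaf [SV, §4.2].
- If $V\to M$ is a smooth relative curve, an element of $c(Y/V)$ is also a relative one-cycle over $M$, compatibly with base change [SV, §3.7].
- Suppose a Cartier divisor meets the support of a relative one-cycle in a set that is quasi-finite over the base. Then their intersection is a relative zero-cycle. It commutes with every base change under which the divisor remains Cartier [Voe2, §3].

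**(F4) Loops** [Bac, Proposition 2.8]. Over a perfect field, $L_{\mathrm{mot}}\Omega_GP\to\Omega_GL_{\mathrm{mot}}P$ is an equivalence for every additive presheaf $P$ with framed transfers. The reference treats grouplike presheaves of spaces, and the version for spectra follows by applying it to each $\Omega^\infty\Sigma^jP$. Finite syntomic transfers give framed transfers by forgetting the framing.

**(F5) Kan extension** [EHKSY3, Proposition A.0.4]. Let $\mathcal X$ be a smooth algebraic stack over a ring $A$, with quasi-affine diagonal. As a functor on $A$-algebras, $\mathcal X$ is left Kan extended from smooth $A$-algebras.

**(F6) Motivic cohomology.** As a commutative algebra, $H_S$ is the framed suspension spectrum of the constant sheaf $\mathbb Z$ with its degree transfers [Hoy2, Theorem 21]. Over a perfect field, $H_k$ is effective and its level zero is the constant sheaf $\mathbb Z$.

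We recall the construction of $\mu$; compare [Zha, §2]. Taking cycles is a symmetric monoidal functor from framed to finite correspondences, which factors through finite syntomic correspondences [EHKSY1, §5.3]. Along it, $\mathrm{Cor}_S(-,S)$ restricts to $\mathbb Z$ with its degree transfers. Adjunction and (F6) give $\mu_{\mathbb Z}$.

For $g:S'\to S$, pullback of cycles induces the exchange map $\tau_g:g^*H^V_S\to H^V_{S'}$. We define $\mu_S$ as the pullback of $\mu_{\mathbb Z}$ followed by the exchange map. Then
$$\mu_{S'}=\tau_g\circ g^*\mu_S.\tag{2}$$

## 3. Theories with finite supports

**Definition 3.1.** A *theory* $\Phi$ over $S$ assigns an abelian group $\Phi(Y/U)$ to each $U\in Sm_S$ and each separated $U$-scheme $Y$ of finite type. It has functorial push-forwards along $U$-morphisms. It has functorial pullbacks $\Phi(Y/U)\to\Phi(Y_{U'}/U')$ along $S$-morphisms $U'\to U$, and these commute with push-forwards. We require:

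- **(T1)** $\Phi(Y/U)\oplus\Phi(Y'/U)\to\Phi(Y\sqcup Y'/U)$ is an isomorphism.
- **(T2)** $\Phi(Y/U)=\operatorname{colim}_Z\Phi(Z/U)$, where $Z$ runs through the closed subschemes of $Y$ that are finite over $U$.

The colimit in (T2) is filtered. So theories form an abelian category, in which kernels, cokernels and direct sums are computed objectwise.

Let $f:Z_0\to U_0$ be finite, with $U_0\in Sm_S$. For an $S$-morphism $a:U\to U_0$, write $f_a:Z_a\to U$ for the base change of $f$. Define
$$\Phi_f(Y/U)=\bigoplus_{a:U\to U_0}\ \bigoplus_{C\in\pi_0(Z_a)}\mathbb Z[\operatorname{Hom}_U(C,Y)].$$
Push-forward is composition. Pullback along $U'\to U$ sends a generator $(a,C,h)$ to the sum of the restrictions of $h_{U'}$ to the connected components of $C_{U'}$.

Axiom (T1) holds because $C$ is connected. Axiom (T2) holds because the scheme-theoretic image of $C$ in $Y$ is finite over $U$. So $\Phi_f$ is a theory.

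**Lemma 3.2.** *Every theory has a left resolution by direct sums of theories $\Phi_f$.*

*Proof.* Let $\alpha\in\Phi(Z_0/U_0)$. By (T1), $a^*\alpha$ has components $(a^*\alpha)_C\in\Phi(C/U)$, indexed by $C\in\pi_0(Z_a)$. The rule
$$(a,C,h)\longmapsto h_*(a^*\alpha)_C$$
commutes with push-forwards and pullbacks. It defines a morphism $\Phi_f\to\Phi$ whose image contains $\alpha$. By (T2), the sum of these morphisms over all pairs $(f,\alpha)$ is surjective. Apply the same construction to its kernel, and repeat. ∎

For a theory $\Phi$ and $X\in Sm_S$, define a presheaf $F_\Phi(X)$ by $U\mapsto\Phi(X_U/U)$. A point $y\in Y(U)$ gives a $U$-morphism $(\mathrm{id},y):X_U\to(X\times Y)_U$. Pushing forward along it defines pairings
$$F_\Phi(X)\wedge Y_+\to F_\Phi(X\times Y).\tag{3}$$

Let $F_\Phi(X)_n$ be the summand of $F_\Phi(X\times\mathbb G_m^n)$ that is reduced in each of the $n$ coordinates. The pairings make these presheaves into a prespectrum $\mathbf F_\Phi(X)$. They also define an *assembly map*
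$$\theta_X:X_+\wedge\mathbf F_\Phi(S)\to\mathbf F_\Phi(X).$$

**Proposition 3.3.** *Let $\Phi$ be a theory.*

1. *The map $\theta_X$ is a stable equivalence for every $X\in Sm_S$.*
2. *The spectrum $Q\mathbf F_\Phi(S)$ lies in the localizing subcategory generated by the objects $u_\sharp f_*\mathbf 1_Z$, where $u:U\to S$ is smooth and $f:Z\to U$ is finite.*
3. *The functor $F_\Phi$ sends each Nisnevich distinguished square to a Mayer–Vietoris sequence that is short exact after sheafification.*

*Proof.* The functor $\Phi\mapsto F_\Phi(X)$ is exact and preserves direct sums. A resolution as in Lemma 3.2 therefore expresses $\mathbf F_\Phi(X)$ through shifts, sums, extensions and a sequential colimit of prespectra $\mathbf F_{\Phi_f}(X)$. This expression is natural in $X$ and compatible with (3). So for all three statements we may assume $\Phi=\Phi_f$. Let $u:U_0\to S$ be the structure map.

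The stalk of $F_\Phi(X)$ at a henselian local scheme is a direct sum of groups $\mathbb Z[X(C)]$. The index set does not depend on $X$. Each $C$ is connected and finite over a henselian local scheme, so it is henselian local. On $C$-points, a distinguished square becomes a pushout of sets along an injection. This proves (3).

*Step 1: passage to a slice site.* Let $\mathcal S=Sm_S/U_0$. Its objects are all $S$-morphisms $a:U\to U_0$ with $U\in Sm_S$; the map $a$ need not be smooth. Define a presheaf on $\mathcal S$ by
$$F'(X)(U,a)=\bigoplus_{C\in\pi_0(Z_a)}\mathbb Z[X(C)].$$
As before, we obtain prespectra $\mathbf F'(X)$ and assembly maps $\theta'_X$.

Put $(u_\natural P)(U)=\bigoplus_aP(U,a)$. This functor commutes with $Y_+\wedge-$ for all $Y\in Sm_S$, and $\theta_X=u_\natural\theta'_X$. Its right adjoint is restriction to $\mathcal S$, which preserves local prespectra. Hence $u_\natural$ preserves stable equivalences.

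For $(U,a)\in\mathcal S$, let $r_a$ be restriction along $Sm_U\to\mathcal S$. It commutes with colimits, $\Omega_G$, $L_{\mathbb A^1}$ and Nisnevich sheafification, and hence with $Q$. The functors $r_a$ are jointly conservative. So they jointly detect stable equivalences.

*Step 2: finite push-forward.* Let $g:Z\to U$ be finite. Consider presheaves on $Sm_Z$ that send finite disjoint unions to products. For such a presheaf $P$, each Nisnevich stalk of $g_*P$ is a finite sum of stalks of $P$. Since $g_*$ also preserves sheaves, it commutes with sheafification on these presheaves.

The functor $g_*$ commutes with colimits, $\Omega_G$ and $L_{\mathbb A^1}$ as well. It therefore commutes with $Q$ on prespectra whose levels send finite disjoint unions to products.

*Step 3: proof of (1).* Let $\mathbf A_a(X)$ be the prespectrum over $Z_a$ whose level $n$ is the reduced summand of
$$V\longmapsto\bigoplus_{C\in\pi_0(V)}\mathbb Z[(X\times\mathbb G_m^n)(C)].$$
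Its levels send finite disjoint unions to products. They are locally equivalent to the reduced free abelian presheaves on $X_+\wedge G^{\wedge n}$. Hence
$$Q\mathbf A_a(X)\simeq\Sigma^\infty_+X_{Z_a}\otimes\mathbb Z_{Z_a},$$
where $\mathbb Z_{Z_a}$ is the image in $SH(Z_a)$ of the ordinary Eilenberg–Mac Lane spectrum.

By definition, $r_a\mathbf F'(X)=f_{a*}\mathbf A_a(X)$. By Step 2, $Qr_a\theta'_X$ is the projection map
$$\Sigma^\infty_+X_U\otimes f_{a*}\mathbb Z_{Z_a}\longrightarrow f_{a*}\bigl(f_a^*\Sigma^\infty_+X_U\otimes\mathbb Z_{Z_a}\bigr).$$
This is an equivalence by (F1). By Step 1, $\theta'_X$ and then $\theta_X$ are stable equivalences.

*Step 4: proof of (2).* Let $\ell$ be left Kan extension from $Sm_{U_0}$ to $\mathcal S$, the left adjoint of $r_{\mathrm{id}}$. Evaluating on representables gives $r_a\ell\simeq a^*$ and $u_\natural\ell\simeq u_\sharp$.

Apply $Qr_a$ to the counit $\ell r_{\mathrm{id}}\mathbf F'(S)\to\mathbf F'(S)$. The result is the base change map $a^*f_*\mathbb Z_{Z_0}\to f_{a*}\mathbb Z_{Z_a}$, which is an equivalence by (F1). So the counit is a stable equivalence, and
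$$Q\mathbf F_\Phi(S)\simeq u_\sharp f_*\mathbb Z_{Z_0}.$$
Since $u_\sharp f_*$ preserves colimits, this proves (2). ∎

## 4. Proof of Theorem A

Let $\mathcal C$ be a semiadditive symmetric monoidal $\infty$-category whose tensor product distributes over finite sums. Let $\gamma:Sm_S\to\mathcal C$ be symmetric monoidal, essentially surjective and compatible with finite coproducts. Write $F(X)=\mathcal C(-,X)^{\mathrm{gp}}$. This is a presheaf of connective spectra on $Sm_S$. The tensor product and the diagonal give pairings $F(X)\wedge Y_+\to F(X\times Y)$.

**Definition 4.1.** The category $\mathcal C$ has *finite supports* if there are theories $\Phi_i$ and isomorphisms $\pi_iF(X)\cong F_{\Phi_i}(X)$ of presheaves, for $i\ge0$, that are natural in $X$ and compatible with the pairings.

There are three basic examples.

- **Finite correspondences.** Take $\Phi_0=c$, and $\Phi_i=0$ for $i>0$.
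- **Finite flat correspondences.** Let $\mathcal G(Y/U)$ be the groupoid of finite locally free $U$-schemes with a $U$-morphism to $Y$.
- **$K$-correspondences.** Let $\mathcal G(Y/U)$ be the groupoid of coherent $\mathcal O_Y$-modules that are flat over $U$ and have support finite over $U$. For affine schemes these are the bimodules described by the matrix transfers of [Gar].

In the last two cases, $\mathcal C(U,X)=\mathcal G(X_U/U)$ and $\Phi_i=\pi_i\mathcal G^{\mathrm{gp}}$. Axioms (T1) and (T2) hold already for the groupoids. Group completion preserves finite products and filtered colimits, so they hold for each $\Phi_i$.

Call an additive presheaf on $\mathcal C$ local if its restriction to $Sm_S$ is local. Let $SH^{\mathcal C}(S)$ be the category of local prespectra of additive presheaves on $\mathcal C$. It is the symmetric monoidal category obtained by inverting $G$ [Rob, §2]. For finite correspondences it is $DM(S)$. There is an adjunction
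$$\gamma^*:SH(S)\rightleftarrows SH^{\mathcal C}(S):\gamma_*.$$
Here $\gamma^*$ is symmetric monoidal, and the restriction functor $\gamma_*$ is conservative and preserves colimits.

**Theorem 4.2.** *Suppose $\mathcal C$ has finite supports. Then the projection map $E\otimes\gamma_*\mathbf 1\to\gamma_*\gamma^*E$ is an equivalence for every $E\in SH(S)$, and*
$$\operatorname{Mod}_{\gamma_*\mathbf 1}(SH(S))\simeq SH^{\mathcal C}(S).$$

*Proof.* We first show that restriction of presheaves from $\mathcal C$ to $Sm_S$ preserves motivic equivalences. It preserves colimits, so it suffices to treat the generating equivalences. By Proposition 3.3(3), $F$ sends distinguished squares to locally cocartesian squares. The pairings and the multiplication of $\mathbb A^1$ show that $F(X\times\mathbb A^1)\to F(X)$ is an $\mathbb A^1$-homotopy equivalence. Also $F(\emptyset)=0$.

Restriction preserves local objects and commutes with $\Omega_G$. It therefore commutes with $Q$. For $E=\Sigma^\infty_+X$, the projection map is thus obtained by applying $Q$ to the assembly map
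$$\theta_X:X_+\wedge\mathbf F(S)\to\mathbf F(X)$$
formed from $F$.

Sectionwise Postnikov truncations commute with $\Omega_G$ and with $X_+\wedge-$. So they act on this map of prespectra. Each $\pi_i\theta_X$ is a stable equivalence by Proposition 3.3(1). For finite correspondences only $\pi_0$ occurs, so $\theta_X$ is a stable equivalence.

In general, the cofibre of $Q\theta_X$ agrees with the cofibre of $Q\tau_{\ge i}\theta_X$ for every $i$. It is therefore $i$-connective for every $i$. The same holds after pullback to any residue field, so the cofibre is zero by (F2).

The projection map is compatible with colimits and with tensoring by invertible objects. Hence it is an equivalence for all $E$.

Finally, consider the induced adjunction between $\operatorname{Mod}_{\gamma_*\mathbf 1}(SH(S))$ and $SH^{\mathcal C}(S)$. On a free module, its unit is the projection map. Both adjoints preserve colimits, so the unit is always an equivalence. The right adjoint is conservative, so the adjunction is an equivalence. ∎

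This proves Theorem A.

**Corollary 4.3.** *Let $k$ be a perfect field. Motivic spectra with finite flat transfers, and motivic spectra with $K$-transfers, are each equivalent to $\operatorname{Mod}_{\mathrm{kgl}}(SH(k))$. Moreover, [Gar, Theorem 9.8] holds without inverting the exponential characteristic. In each case $\mathrm{kgl}$ carries the ring structure induced by the correspondences.*

*Proof.* The spectrum $\gamma_*\mathbf 1$ is $\mathrm{kgl}$, by [Bac, §4] in the first case and [GP, Lemma 7.9] in the second. Apply Theorem 4.2.

The proof of [Gar, Theorem 9.8] inverts the characteristic only in [Gar, Proposition 9.7]. That proposition is reduced there to the statement that $\theta_X$ is a stable equivalence for $K$-correspondences, which we have proved integrally. ∎

## 5. Effectivity

**Proposition 5.1.** *Let $x:\operatorname{Spec}k\to S$ be a morphism with $k$ perfect. Then $x^*H^V_S$ is effective.*

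*Proof.* We have $H^V_S=Q\mathbf F_c(S)$. By Proposition 3.3(2) and base change, it suffices to show that $u_\sharp f_*\mathbf 1_Z$ is effective when $u:U\to\operatorname{Spec}k$ is smooth of pure dimension $d$ and $f:Z\to U$ is finite. By (F1), this object is $(uf)_!\Sigma^{f^*\mathcal T_u}\mathbf 1_Z$.

Since $k$ is perfect, $Z_{\mathrm{red}}$ has a finite stratification by smooth connected $k$-schemes $W$. We may assume that $f^*\mathcal T_u$ and the tangent bundle of $W$ are trivial on each stratum. By localization, our object is a finite extension of the objects
$$\Sigma^{2e,e}\Sigma^\infty_+W,\qquad e=d-\dim W.$$
Since $f$ is finite, $e\ge0$. So these objects are effective. ∎

## 6. Cancellation after pullback

In this section $S=\operatorname{Spec}A$. We work with affine smooth schemes, which gives the same category $SH(S)$.

For a presheaf $P$, let $\widetilde P$ be its left Kan extension to all $A$-algebras:
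$$\widetilde P(R)=\operatorname*{colim}_{B\to R,\ B\text{ smooth over }A}P(B).$$
The index category has finite coproducts, so it is sifted. The functor $\widetilde P$ preserves filtered colimits of algebras. For an $A$-algebra $k$, the presheaf pullback of $P$ to $k$ is the restriction of $\widetilde P$ to smooth $k$-algebras.

Let $F_n=\mathrm{Cor}_S(-,G^{\wedge n})$. These are the levels of $\mathbf F_c(S)$.

**Proposition 6.1.** *For every $A$-algebra $R$ and every $n\ge0$, the structure map induces an equivalence*
$$|\widetilde F_n(R[\Delta^\bullet])|\longrightarrow|(\Omega_G\widetilde F_{n+1})(R[\Delta^\bullet])|.$$

The proof occupies the rest of this section. By passing to filtered colimits, we may assume that $R$ is of finite type. Fix a closed embedding $W_0=\operatorname{Spec}R\subset W=\mathbb A^N_S$.

### 6.1. A henselian model

For $T$ smooth and affine over $S$, let $T^h$ denote the henselization of $W\times T$ along $W_0\times T$.

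**Lemma 6.2.** *For every presheaf $P$, restriction induces an equivalence*
$$|\widetilde P((T\times\Delta^\bullet)^h)|\longrightarrow|\widetilde P(W_0\times T\times\Delta^\bullet)|.$$

*Proof.* Both sides preserve colimits in $P$. So we may assume that $P$ is the suspension spectrum of a smooth affine scheme $V$. Write $B_m=\mathcal O((T\times\Delta^m)^h)$, and let $I_m\subset B_m$ be the ideal of $W_0$. We show that $V(B_\bullet)\to V(B_\bullet/I_\bullet)$ is a trivial Kan fibration.

Let $d=t_0\cdots t_m$ be the equation of the boundary of $\Delta^m$. Before henselization, the $m$-th matching ring is the quotient by $d$. Henselization is flat and commutes with quotients. So the $m$-th matching ring of $B_\bullet$ is $B_m/(d)$. The relative matching map is therefore
$$B_m\longrightarrow B_m/(d)\times_{B_m/(d,I_m)}B_m/I_m=B_m/((d)\cap I_m).$$
This map is surjective, and its kernel lies in $I_m$. So it defines a henselian pair. Points of smooth affine schemes lift along henselian pairs [Elk]. This is the required lifting property. ∎

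For $Y\in Sm_S$, put
$$\mathcal Z(T,Y)=\operatorname*{colim}_V\mathrm{Cor}_S(V,Y),$$
where $V$ runs through the affine étale neighbourhoods of $W_0\times T$ in $W\times T$. This group is the value at $T^h$ of the Kan extension of $\mathrm{Cor}_S(-,Y)$. It is a presheaf in $T$, and it is covariant for finite correspondences in $Y$.

Consider $\mathcal Z(T\times\mathbb G_m,Y\times\mathbb G_m)$. Write $t$ for the coordinate on the source $\mathbb G_m$, and $s$ for the coordinate on the target $\mathbb G_m$. Setting $t=1$ and setting $s=1$ define commuting idempotents $e$ and $e'$. Put $\pi=(1-e)(1-e')$.

By Lemma 6.2, it suffices to prove that
$$\sigma:\mathcal Z(\Delta^\bullet,X)\to\pi\,\mathcal Z(\Delta^\bullet\times\mathbb G_m,X\times\mathbb G_m),\qquad\sigma(\alpha)=\pi(\alpha\times\mathrm{id}),\tag{4}$$
is a quasi-isomorphism for all $X\in Sm_S$. Proposition 6.1 is a direct summand of the case $X=\mathbb G_m^n$.

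### 6.2. Cutting by divisors

Let $\delta\in\mathcal Z(T\times\mathbb G_m,Y)$, and let $g\in\mathcal O(T\times Y)[t]$ be monic. Put $M=W\times T$ and $M_0=W_0\times T$. Represent $\delta$ on an étale neighbourhood $V$ of $M_0\times\mathbb G_m$. Let $N\subset V\times Y$ be the intersection of the support of $\delta$ with $\{g=0\}$.

Call $g$ *admissible* for $\delta$ if $N_0=N\times_MM_0$ is finite over $M_0$. This condition does not depend on $V$.

Suppose $g$ is admissible. Then $N\times_MT^h$ has a unique open and closed subscheme $N'$ that contains $N_0$ and is finite over $T^h$. To see this, note that the quasi-finite locus is open and contains $N_0$. By Zariski's main theorem, it embeds as an open subscheme of a finite $T^h$-scheme $\overline N$. The subscheme $N_0$ is open and closed in $\overline N\times_MM_0$, so it lifts to an open and closed subscheme $N'\subset\overline N$. Every nonempty closed subset of $N'$ meets $N_0$. Hence $N'$ lies in the quasi-finite locus, and it is unique.

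This decomposition descends to an étale neighbourhood $M'$ of $M_0$. Remove the complementary part of $N_{M'}$ from $(V\times Y)_{M'}$. Regard $\delta$ as a relative one-cycle over $M'$, and intersect it with the divisor of $g$. By (F3), the result is a relative zero-cycle supported on $N'$. Its push-forward to $M'\times Y$ defines
$$\delta\cdot g\in\mathcal Z(T,Y).$$
The result is unchanged if the support is replaced by a larger closed set for which $g$ is still admissible.

When the polynomials involved are admissible, the following rules hold.

- **(C1)** The element $\delta\cdot g$ is additive in $\delta$ and commutes with pullback in $T$.
- **(C2)** For a $T$-morphism $\phi:T\times Y\to T\times Y'$, we have $(\phi_*\delta)\cdot g=\phi_*(\delta\cdot\phi^*g)$.
- **(C3)** $\delta\cdot(gg')=\delta\cdot g+\delta\cdot g'$.
- **(C4)** For $v\in\mathcal O(T)^\times$, we have $\delta\cdot(t-v)=\delta|_{t=v}$.

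Pullback in $T$ preserves admissibility, and a monic polynomial remains a Cartier divisor after pullback. So compatibility with pullback follows from (F3). The other identities can be checked over the generic points of $M'$. There they are the standard rules for divisors on curves over a field.

**Lemma 6.3.**

1. *A monic polynomial in $\mathcal O(T)[t]$ with invertible constant term is admissible for every $\delta$.*
2. *Given $\delta$ and $b\in\mathcal O(T\times Y)^\times$, the polynomial $t^r-b$ is admissible for all large $r$.*

*Proof.* In (1), the zero locus in $M_0\times\mathbb G_m$ is finite over $M_0$. This gives the claim.

For (2), put $R'=\mathcal O(M_0)$. The support of $\delta$ over $M_0$ is the spectrum of a finite $R'[t^{\pm1}]$-algebra $C$. Choose $j$ such that $t^{-j}b$ is integral over $R'[t^{-1}]$ and $t^jb^{-1}$ is integral over $R'[t]$.

Let $r>j$, and work in $C/(t^r-b)$. There $t^{r-j}$ is integral over $R'[t^{-1}]$, so $t$ is integral over $R'$. Likewise $t^{j-r}$ is integral over $R'[t]$, so $t^{-1}$ is integral over $R'$. Hence $C/(t^r-b)$ is finite over $R'$. ∎

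For $\delta\in\mathcal Z(T\times\mathbb G_m,Y\times\mathbb G_m)$ and $r$ large, define
$$\rho_r(\delta)=\mathrm{pr}_{Y*}\bigl(\delta\cdot(t^r-1)-\delta\cdot(t^r-s)\bigr)\in\mathcal Z(T,Y).$$
For $r\ge2$, counting degrees gives
$$\rho_r(\alpha\times\mathrm{id})=r\alpha-(r-1)\alpha=\alpha.$$
The operation $\rho_r$ vanishes on the image of $e'$, where the two divisors coincide. It vanishes on the image of $e$, where both divisors have degree $r$. Therefore
$$\rho_r\sigma(\alpha)=\alpha.\tag{5}$$

### 6.3. The map (4) is a quasi-isomorphism

*Injectivity.* Suppose $\sigma(\alpha)=\partial\beta$. Choose $r$ large enough for $\beta$. By (C1) and (5), $\alpha=\partial\rho_r(\beta)$.

*Surjectivity.* Represent a homology class by an element
$$\beta=\pi\beta\in\mathcal Z(\Delta^m\times\mathbb G_m,X\times\mathbb G_m)$$
all of whose faces are zero. We write $\sim$ for the relation of being homologous. If an element with an extra $\mathbb A^1$-parameter has all faces zero, then its values at $0$ and $1$ are homologous, by the usual prism decomposition.

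Let $T=\Delta^m\times\mathbb G_m$, where this copy of $\mathbb G_m$ has a new coordinate $v$. Let
$$\bar\beta\in\mathcal Z(T\times\mathbb G_m,X\times\mathbb G_m)$$
be the pullback of $\beta$ that is constant in $v$. For monomials $a,b$ in $s$ and $v$, let
$$[a,b]\in\mathcal Z(T\times\mathbb G_m,X\times\mathbb G_m^2)$$
be the push-forward of $\bar\beta$ along $(x,s)\mapsto(x,a,b)$.

The equation
$$y^2-\bigl(\lambda(s+v)+(1-\lambda)(1+sv)\bigr)y+sv=0$$
defines a finite flat double cover of $\mathbb A^1\times\mathbb G_m^2$, with coordinates $(\lambda,s,v)$. Map this cover to $\mathbb G_m^2$ by $(y,sv/y)$. Composing this correspondence with $[s,v]$ gives a homotopy, with all faces zero, between
$$[s,v]+[v,s]\quad\text{and}\quad[1,sv]+[sv,1].$$

Apply $\rho_r$ with respect to $t$ and the last target coordinate. Take $r$ large enough for the homotopy and for these four terms. By (C1), in the complex $\mathcal Z(\Delta^\bullet\times\mathbb G_m,X\times\mathbb G_m)$ with source coordinate $v$, we get
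$$\rho_r[s,v]+\rho_r[v,s]\sim\rho_r[1,sv]+\rho_r[sv,1].\tag{6}$$

By (C1) and (C2), the four terms are as follows:

- $\rho_r[v,s]=\rho_r(\beta)\times\mathrm{id}$;
- $\rho_r[sv,1]=0$;
- $\rho_r[1,sv]$ lies in the image of $e'$;
- $\rho_r[s,v]=\bar\beta\cdot(t^r-1)-\bar\beta\cdot(t^r-v)$.

To compute the last term, consider
$$g_\lambda=\lambda(t^r-v)(t-1)+(1-\lambda)(t^r-1)(t-v).$$
It is monic with constant term $v$, so it is admissible by Lemma 6.3. Cutting $\bar\beta$ by $g_\lambda$ and using (C3) and (C4) gives
$$\bar\beta\cdot(t^r-v)+e\beta\sim\bar\beta\cdot(t^r-1)+\beta.$$
Since $e\beta=0$, we obtain $\rho_r[s,v]\sim-\beta$.

Now apply $\pi$ to (6). The result is $\sigma\rho_r(\beta)\sim\beta$. This proves surjectivity and completes the proof of Proposition 6.1. ∎

## 7. Proof of Theorem B and Corollary C

### 7.1. Perfect fields

Let $x:\operatorname{Spec}k\to S$ be a morphism with $k$ perfect. The spectrum $H^V$ commutes with restriction to open subschemes. So we may assume $S=\operatorname{Spec}A$.

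Let $P_n$ be the restriction of $\widetilde F_n$ to smooth $k$-algebras. Then $x^*H^V_S$ is the localization of the prespectrum $(P_n)$.

**Lemma 7.1.** *Each $P_n$ is the restriction to affine schemes of an additive presheaf with finite syntomic transfers on $Sm_k$.*

*Proof.* Let $P$ be an additive presheaf on the category of finite syntomic correspondences between smooth affine $S$-schemes. Let $P'$ be its left Kan extension, along base change, to finite syntomic correspondences between smooth $k$-schemes. We claim that the natural map $\widetilde P(R)\to P'(R)$ is an equivalence for every smooth $k$-algebra $R$. Taking $P=F_n$ then proves the lemma.

Both sides preserve colimits in $P$. So we may take $P=\mathcal X^{\mathrm{gp}}$, where $\mathcal X$ classifies finite syntomic schemes with a map to a fixed smooth affine $S$-scheme $X$. Then $P'(R)=\mathcal X(R)^{\mathrm{gp}}$.

The colimit defining $\widetilde P$ is sifted. Such colimits of commutative monoids are computed on underlying spaces, and group completion preserves colimits. It therefore suffices to show that $\mathcal X$ is left Kan extended from smooth $A$-algebras.

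The stack of finite locally free schemes of degree $d$ is a quotient of an affine scheme by $GL_d$, so it has affine diagonal. Its syntomic locus is open. This locus is smooth, because deformations of affine local complete intersections are unobstructed. The stack $\mathcal X$ is smooth and affine over the union of these loci, since it is a Weil restriction of $X$. Hence (F5) applies. ∎

*Proof of Theorem B(1).* Consider the maps
$$L_{\mathrm{mot}}P_n\longrightarrow L_{\mathrm{mot}}\Omega_GP_{n+1}\longrightarrow\Omega_GL_{\mathrm{mot}}P_{n+1}.$$
The first is an equivalence by Proposition 6.1. The second is an equivalence by Lemma 7.1 and (F4). So the prespectrum $(L_{\mathrm{mot}}P_n)$ is already local, and level zero of $x^*H^V_S$ is $L_{\mathrm{mot}}P_0$.

The presheaf $F_0$ is the constant sheaf $\mathbb Z$. Hence $L_{\mathrm{mot}}P_0$ is the constant sheaf $\mathbb Z$ on $Sm_k$, generated by the unit. Since $x^*\mu_S$ is unital, it is an equivalence on level zero.

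Thus the cofibre of $x^*\mu_S$ is right orthogonal to all effective spectra. It is also effective, by (F6) and Proposition 5.1. So it is zero. ∎

### 7.2. Regular morphisms

**Lemma 7.2.** *If $g:S'\to S$ is a regular morphism, then $\tau_g$ is an equivalence.*

*Proof.* We may assume that both schemes are affine, with $S=\operatorname{Spec}A$. Let $R$ be a smooth algebra over $\mathcal O(S')$. By Popescu's theorem [Sta, Tag 07GC], $R$ is a filtered colimit of smooth $A$-algebras $B_i$. Hence $\widetilde F_n(R)=\operatorname{colim}F_n(B_i)$. It suffices to show that, for $Y\in Sm_S$, the map
$$\operatorname{colim}_ic(Y_{B_i}/B_i)\to c(Y_R/R)$$
is bijective.

*Injectivity.* Let $\alpha\in c(Y_{B_i}/B_i)$. Consider the set of points of $\operatorname{Spec}B_i$ at which $\alpha$ pulls back to a nonzero cycle. This set is constructible. Indeed, over a dense open subset of any integral closed subscheme, $\alpha$ becomes a combination of disjoint finite flat subschemes.

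If $\alpha_R=0$, this set misses the image of $\operatorname{Spec}R$. It then misses the image of $\operatorname{Spec}B_j$ for large $j$. So $\alpha_{B_j}=0$. This argument applies to any cofiltered system of noetherian schemes with affine transition maps and noetherian limit.

*Surjectivity.* Let $\alpha\in c(Y_R/R)$. Its support descends to a closed subscheme $Z\subset Y_{B_i}$ that is finite over $B_i$. By flattening and noetherian induction, there is a proper cdh cover $\mathcal U\to\operatorname{Spec}R$ over which $\alpha$ is an integral combination of finite flat closed subschemes of $Z_{\mathcal U}$.

The cover has sections over the strata of a finite stratification. The cover, the strata, the sections and the flat subschemes all descend to some $B_j$. For $j$ large, we obtain a cdh cover $\mathcal U_j\to\operatorname{Spec}B_j$ and a cycle over $\mathcal U_j$.

The two pullbacks of this cycle to $\mathcal U_j\times_{B_j}\mathcal U_j$ agree in the limit. By injectivity, they agree after enlarging $j$. By cdh descent (F3), the cycle descends to $B_j$, and its pullback to $R$ is $\alpha$. ∎

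*Proof of Theorem B(2).* By (F2), it suffices to consider the pullback of $\mu_S\otimes\Lambda$ to each point $s\in S$.

Suppose $s$ is good, and choose $A\to\mathcal O^h_{S,s}$ as in the definition. Both morphisms from $\operatorname{Spec}\mathcal O^h_{S,s}$, to $S$ and to $\operatorname{Spec}A$, are regular. By Lemma 7.2 and (2), $s^*\mu_S$ is the pullback of $\mu_A$ along $\operatorname{Spec}\kappa(s)\to\operatorname{Spec}A$. This morphism factors through the perfect residue field of $A$. So $s^*\mu_S$ is an equivalence by part (1).

Otherwise, the characteristic of $\kappa(s)$ is invertible in $\Lambda$. By (F2), we may pass to the perfect closure of $\kappa(s)$. Part (1) then applies again. ∎

*Proof of Corollary C.* Statement (1) combines Theorems A and B. Statement (2) follows from Theorem B and (2).

The equivalences in (1) commute with pullback, and hence with its left and right adjoints. Modules over the spectra $H_S$ satisfy localization, because these spectra are stable under pullback and $SH$ satisfies localization. An open subscheme of a good scheme is good. This proves (3).

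Statement (4) follows from (1), because Spitzweck's spectrum represents Bloch–Levine motivic cohomology on smooth schemes over $\mathcal O$ [Spi]. ∎

## References

[Ayo] J. Ayoub, *Les six opérations de Grothendieck et le formalisme des cycles évanescents dans le monde motivique*, Astérisque 314–315 (2007).

[Bac] T. Bachmann, *Cancellation theorem for motivic spaces with finite flat transfers*, Doc. Math. 26 (2021); arXiv:2006.14934.

[BEM] T. Bachmann, E. Elmanto, M. Morrow, *$\mathbb A^1$-invariant motivic cohomology of schemes*, arXiv:2508.09915.

[BH] T. Bachmann, M. Hoyois, *Norms in motivic homotopy theory*, Astérisque 425 (2021).

[CD1] D.-C. Cisinski, F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.

[CD2] D.-C. Cisinski, F. Déglise, *Integral mixed motives in equal characteristic*, Doc. Math., Extra Volume Merkurjev (2015).

[DKØ] A. Druzhinin, H. Kolderup, P. A. Østvær, *The trivial fiber topology and framed motives over the integers*, preprint.

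[EHKSY1] E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, *Motivic infinite loop spaces*, Camb. J. Math. 9 (2021).

[EHKSY2] The same authors, *Framed transfers and motivic fundamental classes*, J. Topol. 13 (2020).

[EHKSY3] The same authors, *Modules over algebraic cobordism*, Forum Math. Pi 8 (2020).

[EKh] E. Elmanto, A. Khan, *Perfection in motivic homotopy theory*, Proc. London Math. Soc. 120 (2020).

[EKo] E. Elmanto, H. Kolderup, *On modules over motivic ring spectra*, Ann. K-Theory 5 (2020).

[Elk] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. École Norm. Sup. 6 (1973).

[Gar] G. Garkusha, *K-theory and matrix transfers*, arXiv:2504.06155.

[GP] G. Garkusha, I. Panin, *On the motivic spectral sequence*, J. Inst. Math. Jussieu 17 (2018).

[HKØ] M. Hoyois, S. Kelly, P. A. Østvær, *The motivic Steenrod algebra in positive characteristic*, J. Eur. Math. Soc. 19 (2017).

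[Hoy1] M. Hoyois, *From algebraic cobordism to motivic cohomology*, J. reine angew. Math. 702 (2015).

[Hoy2] M. Hoyois, *The localization theorem for framed motivic spaces*, Compos. Math. 157 (2021).

[Rob] M. Robalo, *K-theory and the bridge from motives to noncommutative motives*, Adv. Math. 269 (2015).

[RØ] O. Röndigs, P. A. Østvær, *Modules over motivic cohomology*, Adv. Math. 219 (2008).

[Spi] M. Spitzweck, *A commutative $\mathbb P^1$-spectrum representing motivic cohomology over Dedekind domains*, Mém. Soc. Math. Fr. 157 (2018).

[Sta] *The Stacks Project*.

[Sus] A. Suslin, *On the Grayson spectral sequence*, Proc. Steklov Inst. Math. 241 (2003).

[SV] A. Suslin, V. Voevodsky, *Relative cycles and Chow sheaves*, in Ann. of Math. Stud. 143 (2000).

[Voe1] V. Voevodsky, *Open problems in the motivic stable homotopy theory, I*, in *Motives, polylogarithms and Hodge theory*, International Press, 2002.

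[Voe2] V. Voevodsky, *Cancellation theorem*, Doc. Math., Extra Volume Suslin (2010).

[Zha] B. Zhang, *Voevodsky's motives and zeroth slice of motivic sphere*, arXiv:2610.34898.
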